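# Non-oscillation and asymptotics of integrals of log-exp-analytic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(x,t)$, with $x\in\mathbb R$ and $t\in\mathbb R^n$, be definable in $\mathbb R_{\rm an,exp}$ and integrable in $t$. We prove that $F(x)=\int f(x,t)\,dt$ either vanishes for all large $x$ or is asymptotic to a definable function. It follows that $F$ changes sign only finitely often, and that the volumes of one-parameter families of bounded definable sets generate a Hardy field.

## Introduction

The subject of this paper is the behavior, as $x\to+\infty$, of
$$F(x)=\int_{\mathbb R^n}f(x,t)\,dt,\tag{0.1}$$
where $f$ is definable in $\mathbb R_{\rm an,exp}$ and each $f(x,\cdot)$ is Lebesgue integrable. Such a function need not be definable, as Euler's $\Gamma$ shows [DMM2]. Its asymptotic series usually diverge, and the contributions of different parts of $\mathbb R^n$ can cancel beyond all orders. Our main theorem says that whatever survives the cancellation is asymptotic to a definable function.

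Throughout, *definable* refers to $\mathbb R_{\rm an,exp}$, and $\mathcal H$ is the Hardy field of definable germs at $+\infty$. We call (0.1) an *integral* of dimension $n$. It is *proper* if each $f(x,\cdot)$ is bounded and has bounded support.

**Discussion.** Comte, Miller and Servi [CMS] prove that rapid decay of the Fourier transform of a power-constructible function forces exponential decay, at a rate determined by a holomorphic extension. Their work belongs to a program that asks how much tameness survives integration. The answer is known for globally subanalytic integrands [CLR, CM], and for sums of products of their powers and logarithms [CCRS]. For compositions of subanalytic functions and real powers, Soufflet [So] proved non-oscillation for almost all exponents.

In 1997 van den Dries [D] asked whether parametric integrals of o-minimal functions are definable in a larger o-minimal structure. He remarked that he knew no such result for $\mathbb R_{\rm an,exp}$. A positive answer for this structure requires that no function (0.1) oscillate. We prove this in every dimension. We do not prove o-minimality.

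To determine the size of $F$, we multiply it by a definable weight $e^W$ and use two principles.

(I) Up to a small error, $Fe^W$ is a sum of integrals of growing exponentials $e^\phi$. Each exponential can be continued in $x$ until $\arg\phi$ passes $\pi/2$. There it is small and can be cut off. The result is a holomorphic function on a half-strip, bounded on the boundary.

(II) If this function is bounded on the real axis, then its boundary values bound it everywhere.

Thus a qualitative bound for each member of a family of weights becomes a uniform bound. We choose the family so that this is contradictory unless $F$ has a definable size.

The use of Phragmén–Lindelöf theorems on nested domains to prove non-oscillation comes from Ilyashenko [I]. See also Écalle's theory of cohesive functions [Ec], the Hardy field of [GKS], and the recent work on limit cycles [O]. Our charts refine the preparation theorem of Lion and Rolin [LR], which is complexified in a different way in [BCN]. Section 1 states the results that we actually use.

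**Outline.** After the background in Section 1, Section 2 constructs charts. Section 3 proves (I) for certain integrals called pieces, and Section 4 reduces every integral to pieces. Section 5 proves (II) and the following results.

1. **(Asymptotics.)** Every integral is eventually zero or asymptotic to a germ in $\mathcal H$. (See Theorem 5.4.)
2. **(Non-Oscillation.)** The set where an integral is positive is a finite union of points and intervals. (See Corollary 5.5.)
3. **(Hardy Field of Volumes.)** The proper integrals generate a Hardy field that is an immediate extension of $\mathcal H$. (See Corollary 5.6.)

Integrals form a ring, so these statements also apply to polynomials in several integrals. No arithmetic or genericity hypothesis is imposed.

## 1. Background

This section fixes our conventions, recalls the preparation theorem, and introduces the fields whose elements we will continue analytically.

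### 1.1. Conventions

Fix a sufficiently saturated elementary extension $\mathbb U$ of $\mathbb R_{\rm an,exp}$. Identify $\mathcal H$ with the definable closure $\operatorname{dcl}(x)$ of a positive infinite element. The letters $c,C$ usually denote positive reals. We write $a\preceq b$ if $|a|\le C|b|$ for some $C$, and use $\prec,\asymp,\sim$ accordingly. A nonzero element is *new* over a field $k$ if it is not $\asymp$ to any element of $k$.

Let $K$ be an elementary substructure. A *neighborhood* of $t\in\mathbb U^n$ is any $K$-definable set containing $t$. If a neighborhood is chosen for each point of a $K$-definable set, then compactness partitions that set into finitely many definable subsets of the chosen neighborhoods.

When $K$ is generated by a finite tuple, we regard $K$-definable objects as real families over a neighborhood of that tuple. Integrals and estimates over $K$ are meant in this sense. An integral over $K$ is proper if its integrand and support are bounded by an element of $K$.

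Besides basic o-minimality, we use the following facts.

- Standard parts of $K$-definable sets are definable over $\mathbb R$ [MS].
- If $t$ is bounded by an element of $K$, and each $|t-c|$ with $c\in K$ exceeds a positive element of $K$, then $K$ is cofinal in $\operatorname{dcl}(K,t)$ [M].
- A solution of $h'=G(x,h)$, with $G$ definable and $C^1$, is definable in the Pfaffian closure, which is o-minimal [Sp]. We call the germs of that structure *Pfaffian germs*.
- Continuous definable functions have definable $C^1$ approximations within any positive continuous definable error [Es].

If $z>0$ is new over $K$, then all of $[z/2,2z]$ has one type over $K$. The derivative of a $K$-definable function $h$ is monotone there, so
$$|zh'(z)|\preceq |h(z/2)|+|h(z)|+|h(2z)|.\tag{1.1}$$

A function is *restricted in $z$* if it equals $g(t)\Psi(z,\beta(t))$, where $g,\beta$ are definable and $\Psi$ is analytic near a compact set containing the values of $(z,\beta)$. Its integral in $z$ between definable limits is definable. After substituting $\varrho z$ for $z$, with $|\varrho|,|g\varrho|\le1$, its exponential is also restricted. Logarithms, analytic compositions and implicit functions are treated in the same way.

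### 1.2. Preparation

A *closed field* is a subfield of $\mathbb U$ that contains $\mathbb R$ and is closed under restricted analytic functions and real powers. Write $k\langle t\rangle$ for the closed field generated by $t$ over $k$. A closed field that is also closed under $\exp$ and $\log$ is an elementary substructure [DMM1]. A *unit* is a convergent real power series with nonzero constant term.

The next statement is the preparation theorem for real powers [LR], read at one point.

**Proposition 1.1.** *Let $k$ be a closed field and $t\notin k$.*

1. *Suppose that $y=|t-c|$ is new for some $c\in k$. Then every nonzero element of $k\langle t\rangle$ is $ay^qU(a_1y^{q_1},\dots,a_ry^{q_r})$, with $a,a_i\in k$, real $q,q_i$, and a unit $U$ evaluated at infinitesimals.*
2. *Otherwise $k\langle t\rangle$ has no new elements. Given finitely many nonzero elements, there are $c,d\in k$ such that $Y=(t-c)/d$ is infinitesimal and each of them is $aU(Y,a_1,\dots,a_r)$, with $a,a_i\in k$ and $a_i\prec1$. After changing $c$, one can make $d$ infinitely smaller.*

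In case (1), every element of $k\langle t\rangle\setminus k$ is an element of $k$ plus a new element. This property passes to towers of such extensions.

Now suppose that $k$ is also closed under $\log$. If $g\in k$ and $e^g\notin k$, then $e^g$ is new and $k\langle e^g\rangle$ is closed under $\log$. We call this an *exponential step*.

**Construction 1.2.** Given $t\notin k$, put $\ell_0=t$. If some $y_j=|\ell_j-c_j|$ with $c_j\in k$ is new, put $\ell_{j+1}=\log y_j$. Otherwise stop. The elements $y_1,y_2,\dots$ are infinite, and $y_{j+1}\preceq\log y_j$.

In the *free case* the process never stops, and we put $k_0=k\langle y_0,y_1,\dots\rangle$. Every nontrivial monomial in the $y_j$ is then new. In the *small case* the process stops at $\ell_J$, and we put $k_0=k\langle\ell_J\rangle$. In both cases $k_0$ is closed under $\log$, and $\operatorname{dcl}(k,t)$ is obtained from $k_0$ by exponential steps.

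### 1.3. Levels and Bases

For positive infinite $R$, put
$$\Lambda(R)=\exp\big((\log R)^{1/3}\big).$$
An *$R$-field* is a closed field $k$ whose positive elements have as their logarithms exactly the elements of $k$ that are $\preceq\Lambda(R)$. An element is *negligible* if its absolute value is at most $e^{-C\Lambda(R)}$ for every $C$.

**Lemma 1.3.** *Let $k$ be an $R$-field and $|t|\le e^{C\Lambda(R)}$.*

1. *If $t\in\operatorname{dcl}(k)$, then $t-c$ is negligible for some $c\in k$.*
2. *If no such difference is negligible, then exponential steps over $k_0$ with exponents $\preceq\Lambda(R)$ produce an $R$-field containing $t$.*

In case (2) we call $t$ *generic* over $k$.

*Proof.* For (1), suppose that the assertion holds for the elements of $k'$, and consider a step $k'\langle e^g\rangle$. No $g+\log a$ with $a\in k'$ is $\preceq\Lambda(R)$. Otherwise it would be infinitely close to an element of $k$, and $e^g$ would lie in $k'$. So every monomial $ae^{qg}$ with $q\ne0$ is negligible or has negligible inverse. Proposition 1.1(1) now gives the assertion for $k'\langle e^g\rangle$.

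For (2), the logarithms of the positive elements of $k_0$ are $\preceq\Lambda(R)$, and the allowed steps preserve this. ∎

If $R$ exceeds some infinite germ, let $\mathcal H_R$ be the $R$-field generated by all sufficiently deep iterated logarithms of $x$.

**Definition 1.4.** A *base* is a pair $(K,\nu)$, where $\nu$ exceeds some infinite germ and $K$ is either $\mathcal H$ or $\operatorname{dcl}(\mathcal H,Z)$ with $Z$ generic over $\mathcal H_\nu$. For $R\succeq\nu$, let $K_R\subseteq K$ be the $R$-field generated by $\mathcal H_R$ and, if present, $Z$. We require that $\nu\in K_\nu$.

Note that $\operatorname{dcl}(K_R)=K$.

**Lemma 1.5.** *Given finitely many nonzero elements of $K$, there is a real subspace $\mathcal X\subseteq K$ with the following properties.*

1. *Each given element is $e^{X_0}U(e^{-X_1},\dots,e^{-X_r})$, with $X_i\in\mathcal X$ and a unit $U$ evaluated at infinitesimals.*
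2. *Each $X\in\mathcal X$ is a finite sum of such expressions, with $e^{X_0}\preceq X$ and all $X_i\preceq\log(2+|X|)+\Lambda(\nu)$.*
3. *If $X\in\mathcal X$, $R\succeq\nu$ and $\log(2+|X|)\preceq\Lambda(R)$, then $X\in K_R$.*

*When $K=\mathcal H$, one space $\mathcal X$ serves for all elements and all $\nu$, and it is complementary to the bounded germs.*

*Proof.* The given elements lie in a finite tower of steps $e^{g_i}$ over $K_\nu$. By Gaussian elimination, the $g_i\succ\Lambda(\nu)$ can be taken to have distinct orders of magnitude. Prepare each $g_i$ in the preceding monomials, and delete the variables $e^{-X}$ with $X\succ\log|g_i|+\Lambda(\nu)$. This changes $g_i$ infinitesimally and does not change the tower. Let $\mathcal X$ be spanned by the $g_i$ and the logarithms of the positive elements of $K_\nu$.

For $K=\mathcal H$, take the purely infinite germs of [KS, §2]. There each germ is written in the form (1), with exponents of lower exponential height. It is expanded as a convergent sum of monomials, and it is purely infinite if all these monomials are infinite. The deletion above does not change such a germ, which gives (2).

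In both cases (3) follows from (2) by induction. ∎

## 2. Charts

We need coordinates in which every nonconstant exponent has a large gradient.

**Definition 2.1.** Let $t\in\mathbb U^n$ be independent over $K$. A *chart* at $t$ has coordinates $Y_j\in\operatorname{dcl}(K,t_1,\dots,t_j)$. Each is positive infinite (*free*) or infinitesimal (*small*). Let $b$ be the tuple of small coordinates. Put $\hat Y_j=\log Y_j$ if $Y_j$ is free, and $\hat Y_j=Y_j$ otherwise. Gradients are taken in $\hat Y$.

The chart also has an ordered list of *basic exponents* $u$, each with an infinite *scale* $\|u\|$. An *exponent* is a formal sum $\lambda=X+\sum q_uu$, with $X\in\mathcal X$ and real $q_u$. Its scale $\|\lambda\|$ is the maximum of $1$, $|X|$ and the $\|u\|$ with $q_u\ne0$. It is *plain* if $\|\lambda\|\asymp1+|\lambda|$. A *series* is an expression
$$e^\lambda U(e^{-\eta_1},\dots,e^{-\eta_r},b),$$
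where $U$ is a convergent power series and the $\eta_j$ are positive, infinite and plain.

Each basic exponent is either a free coordinate, which is its own scale, or a series in earlier basic exponents, whose leading monomial $e^\lambda$ is its scale.

In the next proposition, either $K$ comes from a base and $\mathcal X$ from Lemma 1.5, or $K$ is arbitrary and $\mathcal X=K$.

**Proposition 2.2.** *Given finitely many nonzero elements of $\operatorname{dcl}(K,t)$, there is a chart with the following properties.*

1. *Each given element is a series with $U$ a unit and $\lambda$ plain. The Jacobian $dt/dY$ is a product of such series.*
2. *All exponents in the series of a basic exponent $u$ have scale $\preceq\log\|u\|$.*
3. *Let $\lambda\ne0$ be a combination of basic exponents, with scale $R$. Then $|\nabla\lambda|\ge R(\log R)^{-C}$. Moreover, $\lambda/R$ is bounded and restricted on the complex $\hat Y$-polydisc of radius $(\log R)^{-C}$.*
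4. *Let $M\succ1$. Suppose that $|t_j|\le e^M$ and $|t_j-c|\ge e^{-M}$ for all $j$ and all $c\in\operatorname{dcl}(K,t_1,\dots,t_{j-1})$. Then the free coordinates, and the scale of the leading exponent of $dt/dY$, are $\preceq M$.*

*Proof.* We use induction on $n$. Apply Construction 1.2 to $t_n$ over $k=\operatorname{dcl}(K,t_1,\dots,t_{n-1})$. Choose steps $e^{g_1},\dots,e^{g_m}$ over $k_0$ that generate the given elements and the $y_j$.

*Free case.* Choose $J$ so that these data involve only $y_0,\dots,y_J$, and put $Y=y_{J+1}$. Subtract from each $g_i$ an element of $k$ and a combination of $y_1,\dots,y_J,g_1,\dots,g_{i-1}$. In this way we arrange that
$$Y,\ y_J,\dots,y_1,\ g_1,\dots,g_m$$
are new over $k$ and have distinct orders of magnitude. These are the added basic exponents. Here $|dt_n/dY|=y_0\cdots y_J$.

*Small case.* Put $\ell_J=c+dY$ with $0<d\le|\ell_J|$, so that $|dt_n/dY|=d\,y_0\cdots y_{J-1}$. Elimination over $k_0$ writes $g_i$ as $h_i+z_i$ plus a combination of earlier $z_l$, where $h_i\in k_0$. Discard $z_i$ if it is finite. The remaining $z_i$ are new and have distinct orders of magnitude.

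Choose a basis of the span of the $h_i$ modulo $k$ whose derivatives have distinct orders of magnitude. Preparing these derivatives gives $h-h|_{Y=0}=aYU$ for each basis element $h$, with $a\in k$ and $U$ a unit. If $a$ is finite, absorb $e^{aYU}$ in the units. Otherwise take $aYU$ as a *linear* basic exponent. The $z_i$ are the other added basic exponents.

*Statements (1), (2) and (4).* By Proposition 1.1, the data are now expressed through finitely many monomials $e^{h+z}$. Here $z$ is zero or new, and $h$ lies in $k$ in the free case and in $k_0$ in the small case. In the small case, shrink $d$ so that $dh/dY\prec h$ for each nonzero $h$ that occurs. Apply the induction hypothesis to the elements of $k$ that occur, including each $e^{h}$ or $e^{h|_{Y=0}}$. A new element cannot cancel an element of $k$, so the exponents are plain. This proves (1).

Next go through the basic exponents in order. Delete from the series of $u$ the variables $e^{-\eta}$ with $\eta\succ\log\|u\|$. The change in $u$ is a sum of infinitesimal series, with infinitesimal gradient, and its exponential is absorbed in the units. This proves (2). Statement (4) follows from the two formulas for $dt_n/dY$.

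*Statement (3).* The upper bound follows from (2) by induction, since the inner exponents vary boundedly on the polydisc.

For the lower bound, first let $\lambda$ involve only the exponents added for $t_n$. If $z$ is a nonzero combination of the nonlinear ones, apply (1.1) to $\hat Y$ as a function of $z$. This gives $|\partial z/\partial\hat Y|\succeq|z|/\log|z|$. A combination of the linear ones has derivative $\asymp$ its scale, which is $\asymp$ an element of $k$.

These two derivatives cannot cancel. Indeed, in the small case $\partial z/\partial Y$ is new. Otherwise $z$ would be nonvanishing, with slope of constant order, on an interval over $k$. It would then have constant order on a much smaller interval about $Y$, and so would not be new.

For general $\lambda$, let $R_j$ be the scale of the part added for $t_j$. Choose $j$ maximizing $R_j(\log R)^{C'j}$, with $C'$ large. The parts of lower index do not depend on $Y_j$, and the upper bound shows that the parts of higher index contribute less to $\partial\lambda/\partial\hat Y_j$. ∎

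**Corollary 2.3.** *For an integral (0.1), there is a definable $M(x,\varepsilon)$ such that $|f(x,\cdot)|$ has integral at most $\varepsilon$ over $\{|t|+|f|>M(x,\varepsilon)\}$.*

*Proof.* In a one-variable chart, a positive form is $ae^\lambda U\,dY$, with $a$ constant and $\lambda$ a combination of basic exponents. It is comparable to $d(aY)$ if $\lambda=0$. Otherwise it is comparable to $d(ae^\lambda/\lambda_Y)$, because $\lambda_{YY}\prec\lambda_Y^2$ by (3). By compactness and Fubini's theorem, every integral of a nonnegative definable family is therefore within a constant factor of a definable function with values in $[0,\infty]$. Apply this to the tails, with $(x,M)$ as parameters. ∎

## 3. Holomorphic Extensions of Growing Integrals

Fix a base $(K,\nu)$. This section deforms a domain of integration as $x$ moves to $x+iy$. We first show that the necessary estimates pass from coordinates to functions.

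### 3.1. Controlled Functions

Let $R$ be large, and let
$$x^{-2}\le\delta\le x^{-1},\qquad |y|\delta\le C/\log R,\qquad \epsilon=(\log R)^{-1/3}.$$
Suppose that each coordinate $Y$ is given a real velocity $\dot Y$ and a complex value $Y^*$. A function $g$ given by a formula then has a velocity $\dot g$, by the chain rule, and a complex value $g^*$.

**Definition 3.1.** A function with $|g|\le C\Lambda(R)$ is *controlled* if, possibly after a change of sign, $g\ge-C$ and
$$\delta(cg-C)\le\dot g\le C\delta(1+|g|)^2,\tag{C1}$$
$$|y\dot g|\le C\epsilon(1+|g|),\qquad |g^*-g-iy\dot g|\le C\epsilon|y|(|\dot g|+\delta).\tag{C2}$$

**Lemma 3.2.** *Let $h=e^{g_0}U(e^{-g_1},\dots,e^{-g_r},b)$, where $U$ is a unit with sufficiently small arguments, and the $g_j$ and $b$ are controlled. Then $\log|h|$ is controlled. So is $h$, if $|h|\le C\Lambda(R)$.*

*Proof.* For $j\ge1$ we have $\operatorname{Re}g_j^*\ge g_j/2$. Hence $m=e^{-g_j}$ satisfies $|\dot m|\le C\delta$ and $|m^*-m-iy\dot m|\le C\epsilon|y|\delta$. The same bounds hold for $\log|U|$, so $\log|h|$ is controlled. If $g_0$ is bounded above, they also hold for $h$.

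Otherwise $-C\le\log|h|\le C(\log R)^{1/3}$. Then (C1) gives $|y\dot h/h|\le C\epsilon$ and $\delta|h|\le C(|\dot h|+\delta)$. Exponentiating the estimates for $\log|h|$ gives those for $h$. ∎

**Lemma 3.3.** *Let $t$ be generic over an $R$-field $k$, and list finitely many nonzero elements $h$ of the $R$-field it generates. Near $t$, they are given by formulas in one free or small coordinate $Y$, with $|Y|\le(\log R)^{1/3}$, that have the following property.*

*Suppose that $Y$ and a certain finite list of elements of $k$ are controlled. In the free case, suppose also that*
$$\dot a^--C\delta\le\dot Y\le\dot a^++C\delta\tag{3.1}$$
*for certain listed positive $a^-\prec Y\prec a^+$, where $a^+$ may be absent. Then each $\log|h|$ is controlled, and so is each $h\preceq\Lambda(R)$. Each of these controlled functions $g$ satisfies*
$$|\partial_Yg|\le C|\dot g|/x+\exp_p(x),\tag{3.2}$$
*where the number $p$ of iterated exponentials depends only on the formulas.*

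*Proof.* After an exponential step, every nonzero element has the form in Lemma 3.2, with the $g_j$ in the preceding field. So it suffices to treat $k_0$. The small case follows from Proposition 1.1(2).

In the free case it suffices to treat finitely many linear forms $a+\sum_{i\ge1}q_iy_i$. Take $Y=y_J$ with $J$ large, and use downward induction on the least index $i$ that occurs.

For a form $a+qY$, either $a\prec Y$ or $a\succ Y$. In the first case choose $a^-\ge4|a/q|$ and list $a^--2|a/q|$. In the second choose $a^+\le|a/q|/4$ and list $|a/q|-2a^+$. By (3.1), the velocity of the smaller summand is at most half that of the larger, up to $C\delta$. So the form is controlled.

For $i<J$, the form $a+qy_i$ is a monomial times a unit whose exponents are forms $a'+q'y_{i+1}$. It is therefore controlled by Lemma 3.2. Its absolute value is at least $e^{cy_{i+1}}$. The later summands, and their velocities divided by $\delta$, are $O(y_{i+1}^2)$, so they do not affect the estimates.

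Inequality (3.2) holds for $Y$, and it passes from the $g_j$ to $\log|h|$. It then passes to $h$ with a larger $p$. Indeed, if $\log|h|\ge x^4\exp_p(x)$, then (C1) absorbs the second term of (3.2) in the first. Otherwise $|h|\le\exp_{p+2}(x)$. ∎

The constants obtained in (C1) depend only on the formulas and on the constants assumed in (C1) and (3.1).

### 3.2. Cells

Let $\phi\ge\nu$ be a function on a $K$-definable set $S$. A function on $S$ is *$\phi$-pure* if it has a formula satisfying the following conditions at every point of $S$.

- It is built from the coordinates and constants in $K_\phi$ by ring operations, $\exp$, $\log$ and restricted analytic functions. The last are evaluated away from the boundaries of their domains.
- Its subexpressions, and the reciprocals of the arguments of $\log$, have absolute value at most $e^{C\Lambda(\phi)}$.

We consider integrands
$$G=e^{\phi-m\cdot\eta}\,U(e^{-\eta_1},\dots,e^{-\eta_r},b)\,J,\qquad m\in[0,\infty)^r,\tag{3.3}$$
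where the coordinates and $\phi,\eta_j,b,J$ are $\phi$-pure. We assume that $\phi$ is bounded by an element of $K$, and that $(e^{-\eta_j/2},b)$ lies well inside the polydisc of convergence of $U$.

A *cell* is a set $\{A_j\le Y_j\le B_j\}$ whose coordinates come from applying Lemma 3.3 to each variable in turn, starting with the last. The walls $A_j,B_j$ depend on the earlier coordinates. The level $R\asymp\phi$ is either an element of $K$, or is $\phi$ itself and depends only on $Y_1$.

The first list consists of $R,\phi,\eta_j,\phi/\eta_j,b,J$, omitting functions that vanish. Each later list consists of the elements required at the preceding stage, the walls, and their differences with $a^\pm$. We also list the Jacobians. The elements of $K$ required at the end form the *base list* of the cell.

**Lemma 3.4.** *Up to a null set, $S$ is a disjoint union of finitely many cells and a remainder. These do not depend on $U$ or $m$. The integral of (3.3) over the remainder is a proper integral of lower dimension.*

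*Proof.* At a point where $\phi$ is not new over $K$, choose $R\asymp\phi$ with $R\in K_R$. At any other point put $R=\phi$. Then some partial derivative of $\phi$ has absolute value at least $e^{-C\Lambda(R)}$. Otherwise a definable section of $\phi$, inside the set where its gradient is small, would contradict (1.1). We replace the corresponding variable by $R$ and put it first. By compactness we may assume that all of $S$ is of one of these two kinds.

If the coordinates of a point are successively generic over $K_R$, then the pure functions take their values in the $R$-field $k$ that these coordinates generate. This includes the replaced variable. By Lemma 1.3 it is negligibly close to some $c\in k$. The value of $\phi-R$ at $c$ is negligible and lies in $k$, so it is zero, and the variable equals $c$.

Choose $M$ so that the integrands are restricted on discs of radius $e^{-M\Lambda(R)}$ in each variable. Call an interval *short* if its length is at most $e^{-2M\Lambda(R)}$. A set whose fibers in one direction lie in short intervals can be put in the remainder.

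Now consider the fiber of $S$ in the last variable over a point $t'$. If the coordinates of $t'$ are not successively generic, then the part of $S$ over a neighborhood of $t'$ goes into the remainder. Otherwise they generate an $R$-field $k$. By Lemma 1.3 and compactness, the fiber is covered by finitely many nonoverlapping closed intervals with endpoints in $k$. Each of them is short, or lies in the fiber and carries the formulas of Lemma 3.3.

This description persists over a neighborhood of $t'$, on which the required elements of $k$ are pure functions. Compactness reduces us to the same problem in one variable fewer. If the final variable is $R$, use $k=K_R$ at each cut over $K$, and move each endpoint $c$ a short distance into $K_c$. ∎

### 3.3. Deformation and Extension

We may replace $x$ by one of its iterated logarithms as independent variable. We call this *deepening* $x$.

A *base curve* consists of a definable function $Z(x)$ on $[x_0,\infty)$, if $Z$ is present, and a $1$-Lipschitz definable function $\delta$ with $x^{-2}\le\delta\le x^{-1}$. Along it, elements $h\in K$ become functions of $x$. We put $\dot h=h'$ and $h^*=h(x+iy)$.

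The curve is *admissible* for a base list if every $h$ in the list is holomorphic and controlled at the levels where it is used, and
$$|\dot h|\le\delta\ \text{ if $h$ is finite in $K$},\qquad \delta|h|\le|h|'\le\delta h^2\ \text{ if $h$ is infinite in $K$}.\tag{3.4}$$
We also require that $\log\nu\ge e^x$.

Given an admissible curve, we deform the coordinates of a cell one at a time. Let $Y$ be a coordinate with walls $A,B$. Define an interior velocity $v$ as follows.

- If $Y$ is small, put $v=0$.
- If $Y=Y_1$ is free and $R$ strictly increases with $Y_1$, put $v=\min(2\delta Y^2,\dot a^+)$.
- In the other free cases put $v=\max(\dot a^-,c\delta Y)$, with $c$ small.

Choose cutoffs $\chi_A,\chi_B$ that equal $1$ on the respective walls and are supported in disjoint layers. The layers have width $e^{-O(\Lambda(R))}$, and $Y$ and $\log R$ vary by at most $1$ across them. Put
$$Y^*=Y+(1-\chi_A-\chi_B)\,iyv+\chi_A(A^*-A)+\chi_B(B^*-B),$$
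$$\dot Y=(1-\chi_A-\chi_B)\,v+\chi_A\dot A+\chi_B\dot B.$$
Conditions (C1) and (3.1) hold for $v$, and for $\dot A,\dot B$ in their layers. They are convex, so they hold for $\dot Y$. Condition (C2) follows from the same condition for the walls and from $|Y|\le(\log R)^{1/3}$. By Lemma 3.3, all listed functions, or their logarithms, are controlled.

Consequently there is a constant $\kappa$ such that $\log(\phi/\eta_j)$ has velocity at least $2\delta$ wherever $\phi/\eta_j\ge\kappa$. Since (3.4) has no unspecified constants, **$\kappa$ depends only on the cell**.

**Definition 3.5.** A *piece* is the integral of (3.3) over a cell on which $m\cdot\eta\ge8\kappa\max_j\eta_j$.

Write $\rho=\dot\phi/\phi$ and $\Sigma=\{x+iy:x\ge x_0,\ |y|\le1\}$.

**Proposition 3.6.** *Let $P$ be a piece, and take an admissible curve with $x_0$ large. There is a continuous function $\tilde P$ on $\Sigma$, holomorphic inside, such that:*

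1. *$\tilde P=P+O(1)$ on the real axis;*
2. *$\log|\tilde P(x+iy)|\le C+3\max\{\phi:|y|\rho\le1.6\}$, where the maximum is over the points of the cell above $x$ and is $0$ if there are none.*

*The constants are uniform over curves that are admissible with the same constants. The same conclusions hold for $e^hP$ if $h(x+iy)$ is holomorphic and $|h|\le C\log\phi$ wherever $|y|\rho\le2$.*

*Proof.* We treat $y\ge0$, the other half being symmetric, and consider only points with $y\rho\le2$. By (C1),
$$c\delta\log\phi\le\rho\le C\delta(\log\phi)^2.$$
Thus $y\delta\le C/\log R$, and the deformation is defined. Put $\alpha=\arg\phi^*$. By (C2), $|\phi^*|\sim\phi$ and $\alpha\sim y\rho$. In particular, $y\delta\ge c(\log\phi)^{-2}$ when $\alpha\ge1$.

Let $\chi_1$ increase from $0$ to $1$ as $\phi/\max\eta_j$ goes from $\kappa$ to $2\kappa$. Let $\chi_2$ decrease from $1$ to $0$ as $\alpha-\pi/2$ goes from $y\delta/4$ to $y\delta/2$. On the support of $\chi=\chi_1\chi_2$ we have $y\rho\le1.6$ and
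$$|\eta_j^*|\sim\eta_j,\qquad -Cy\delta\le\arg\eta_j^*\le\alpha-y\delta\le\pi/2-y\delta/2.\tag{3.5}$$
If $\eta_j\le\Lambda(\phi)$, then $\arg\eta_j^*=o(1)$ by (C1). Otherwise $\operatorname{Re}\eta_j^*\ge c\eta_j(\log\phi)^{-2}$, which is large. In both cases $U(e^{-\eta^*},b^*)$ is defined and bounded.

Include the Jacobian of the cell in $G$, and put
$$P_1(x+iy)=\int\chi\,G(x+iy,Y^*)\,dY^*.$$
On the real axis, the discarded part of the cell has $\phi-m\cdot\eta\le-\phi$. All $|Y_j|$ are at most $\log\phi$, so $P_1$ satisfies (1). It clearly satisfies (2).

We claim that on the support of $d\chi$,
$$\operatorname{Re}(\phi^*-m\cdot\eta^*)\le-c\phi(\log\phi)^{-2}.\tag{3.6}$$
Where $\chi_2$ varies, $\operatorname{Re}\phi^*$ has this bound and $\operatorname{Re}\eta_j^*\ge0$. Where $\chi_1$ varies, $m\cdot\eta\ge4\phi$, and the claim follows from (3.5).

Put $\tau=x+iy$. The form $G\,dY^*\wedge d\tau$ is the pullback of a holomorphic form of top degree, so it is closed. It vanishes on each wall, because the wall is mapped into a complex hypersurface. By Stokes' theorem, $dP_1\wedge d\tau$ is, up to sign, the fiber integral of $d\chi\wedge G\,dY^*\wedge d\tau$.

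The formulas for $Y^*$ and $\chi$ have first derivatives at most $e^{C\Lambda(R)}$. So (3.6) shows that $\bar\partial P_1$ is bounded. Subtract from $P_1$ the convolution of $\bar\partial P_1$ with $e^{-\tau^2}/(\pi\tau)$. This convolution is bounded on $\Sigma$, and the difference is the required $\tilde P$. A factor $|e^h|\le\phi^C$ does not affect the argument. ∎

**Lemma 3.7.** *Suppose that $x$ is sufficiently deep, depending only on the cell. Along every Pfaffian germ of points of the cell, eventually $\rho\ge0.9\,(\log\phi)'$. Here the prime is the derivative along the germ.*

*Proof.* If $R\in K$, both $\rho$ and $(\log\phi)'$ are asymptotic to $(\log R)'$. Otherwise, with $Y=Y_1$,
$$(\log\phi)'=\rho+(Y'-\dot Y)\,\partial_Y\log R.$$
Deepen $x$ until $\log\nu\ge\exp_{p+1}(x)$. Then $\partial_Y\log R=o(\rho)$ by (3.2).

Bounded germs have bounded derivatives. So $|Y'-\dot Y|\le C$ if $Y$ is small, and $|Y'-\dot A|\le C$ in the layer at $A$. If $Y$ is free, then $a^-\le Y\le a^+$, and comparison of $Y$ with $x$ gives
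$$\max\big(\dot a^-,\,Y/(2x)\big)-C\le Y'\le\min\big(\dot a^+,\,2Y^2/x^2\big)+C.$$
By the choice of $v$, we have $Y'-\dot Y\le C$ when $R$ increases with $Y$, and $Y'-\dot Y\ge-C$ when it decreases. Hence $(\log\phi)'\le(1+o(1))\rho$. ∎

## 4. Reduction to Pieces

An integral over $K$ is *reducible* if it is a finite sum of terms of three kinds:

- proper integrals of lower dimension;
- functions that are $O(e^{C\nu})$;
- functions $P$ such that $e^{-C\nu}P$ is a piece for all large $C$.

For the last kind, $\nu$ is included among the $\eta_j$. A form is reducible on a set if its integral over every definable subset is reducible. By compactness, this is a local property.

The forms below are bounded, and their domains are bounded. Suppose that a coordinate $t_j$ of a point is closer to some element of $\operatorname{dcl}(K,t_1,\dots,t_{j-1})$ than every positive element of $K$. Then the form has mass at most $1$ on a neighborhood, and we ignore such points. At the other points $K$ is cofinal in $\operatorname{dcl}(K,t)$. So every function we construct is bounded near the point, and the resulting integrals are proper.

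We repeatedly use Taylor's formula in the following form.

(T) For each $m\in\mathbb N$, the series $U(z_1,\dots,z_r,b)$ is $(z_1\cdots z_r)^m\tilde U$ plus a finite sum of monomials times series in fewer of the $z_j$.

### 4.1. Slabs

A *slab* is a form
$$e^\sigma g(t)\,\Psi\big(\sigma/L(t),\beta(t)\big)\,d\sigma\,dt$$
with $\Psi$ restricted analytic, on a set where $L\ge\nu$, $|\sigma|\le2L^{1/4}$, and $|t|,|\log|g||\le C\log L$.

**Lemma 4.1.** *A slab is reducible, with pieces that satisfy $\phi\ge\log L$.*

*Proof.* Work near one point, and put $M=L^{1/3}$. Suppose that $|t_j-c|\le e^{-M}$ for some definable function $c$ of the earlier coordinates. Then the integral in $\sigma$ is at most $L^{-1}|t_j-c|^{-1/2}$, which has bounded integral.

Otherwise take a chart at $t$ for $g$, $L$, and the nonzero components of $\beta$ minus its standard part. Let $\gamma$ be the leading exponent of $L$, and put $\zeta=\sigma e^{-\gamma}$. The form becomes
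$$e^{\sigma+\lambda}U(\zeta,e^{-\eta_1},\dots,e^{-\eta_r},b)\,d\sigma\,dY.\tag{4.1}$$
By Proposition 2.2(4), the free coordinates and $\|\lambda\|$ are $\preceq M$. Deleting the variables with $\eta_j\succ M$ costs a bounded error. Fix a neighborhood on which these bounds, and the inequalities of the chart, hold with fixed constants.

We show by induction on $r$ that every form (4.1) with $\|\lambda\|\le CM$ is reducible on this neighborhood. Put $s=\sigma+\lambda$ and $\mu=\nu+\log L$. A term that is polynomial in $\zeta$ has a definable primitive in $\sigma$, so it gives an integral of lower dimension.

On a region $s\le C\mu$, expand in $\zeta$. Since $|\zeta|\le L^{-1/2}$, the remainder can be made $O(e^{C\nu}L^{-C'})$ for any $C'$. All coordinates are at most $L$, so its integral is $O(e^{C\nu})$.

On a region $s\le\eta_j$, write $U=U|_{z_j=0}+z_j\tilde U$. The first term is covered by induction, and the second by the preceding paragraph.

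It remains to treat the region $s\ge\max(\mu,\eta_1,\dots,\eta_r)$. Use $(s,\hat Y)$ as coordinates, and let $\phi$ be $s$ plus the sum of the $\hat Y_j$ for free $Y_j$. Then $\phi\asymp s$, and every exponent of scale at most $Cs$ is $\phi$-pure.

By Proposition 2.2(2) and Lemma 1.5(2), the function $\zeta=(s-\lambda)e^{-\gamma}$ is a finite sum of terms $e^{-\eta'}U'(e^{-\eta''},b)$. Here $\eta'\ge\frac12\log L$, and all the $\eta',\eta''$ are pure and at most $C\mu$. For the summands coming from $s$ and from a free $Y_j$, take $\eta'=\gamma-\log s$ and $\eta'=\gamma-\hat Y_j$. So the form is of type (3.3), and Lemma 3.4 applies.

Having fixed the cells, apply (T) in the variables $\zeta,z_1,\dots,z_r$. Terms that are polynomial in $\zeta$ or in some $z_j$ have already been treated. For large $m$ and $C$, the term with the factor $e^{-C\nu}(\zeta z_1\cdots z_r)^m$ is a sum of pieces. ∎

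### 4.2. Blocks

A *block* is a form $e^\phi U(e^{-\eta_1},\dots,e^{-\eta_r},b)\,dY$ in a chart, together with a neighborhood and a function $R$, which is a maximum of $\nu$ and finitely many scales. We require that on the neighborhood $\|\eta_j\|\le C\eta_j$, and that $\|\phi\|$, the $\|\eta_j\|$ and the free coordinates are at most $CR$. We also require one of the following conditions.

(B1) $R\le\nu^C$.

(B2) $R\ge\nu^{10}$, and for every $m\in\mathbb N^r$,
$$|\phi-m\cdot\eta|\le R^{0.1}\ \Longrightarrow\ |\nabla(\phi-m\cdot\eta)|\ge R^{0.75}.$$

**Lemma 4.2.** *A block is reducible, with pieces whose exponent $\phi$ is at least $c\log R$.*

*Proof.* We use induction on $r$. The terms produced by (T) are blocks on the same neighborhood.

Put $R_1=\nu$ in case (B1) and $R_1=R^{0.1}$ in case (B2). Where $\phi\ge R_1$, the data are $\phi$-pure in the coordinates $\hat Y$. Apply Lemma 3.4, and then apply (T) with $m\ge8\kappa$. This treats the region $\phi\ge R_1$. In case (B1), the rest has mass $O(e^{2\nu})$.

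Assume (B2) and $\phi\le R_1$. Where $\phi\le-R_1$, the mass is bounded. Where some $\eta_j\ge R_1$, expand to order two in $e^{-\eta_j}$. The remainder has bounded mass, and induction covers the other terms.

On what is left, $|\phi|$ and all the $\eta_j$ are at most $R^{0.1}$. After partitioning, we may assume that $|\partial\phi/\partial\hat Y_1|\ge cR^{0.75}$. By Proposition 2.2(3), the second derivatives of $\phi$ are at most $R^{1.01}$ nearby. So each point lies within $R^{-0.6}$ of a zero of $\phi$ in the direction of $\hat Y_1$.

On the disc of radius $R^{-0.3}$ about this zero, $\partial\phi/\partial\hat Y_1$ changes by a factor $1+o(1)$, and each $\eta_j$ changes by $o(1)$. Take $\sigma=\phi$ as a coordinate, and let $L$ be the value of $R^{0.4}$ at the zero. The form is then a slab, and Lemma 4.1 applies. ∎

**Lemma 4.3.** *Near the point of a chart, a series times $dY$ is a finite sum of blocks, forms independent of one coordinate, and forms of bounded mass.*

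*Proof.* We use induction on $r$. Let $\phi$ be the leading exponent, and let $R$ be the maximum of $\nu$, $\|\phi\|$ and the $\|\eta_j\|$. If a free coordinate is $\succ R$, the form is independent of it. Assume that there is no such coordinate. If $R\le\nu^C$, we have a block, so assume that this fails for every $C$.

Let $\eta_1$ be the largest $\eta_j$. If $\eta_1\ge R^{0.8}$ and $\phi\le C\eta_1$, expand in $e^{-\eta_1}$ until the remainder is $O(e^{-\eta_1})$. The remainder has bounded mass, and induction covers the other terms. We verify (B2) in the two remaining cases.

First suppose that all $\eta_j\le R^{0.8}$. If $\phi$ involves a basic exponent of scale at least $R^{0.99}$, then (B2) follows from Proposition 2.2(3). Otherwise $|\phi|\asymp R$, and (B2) is vacuous.

Next suppose that $\phi$ is positive and $\phi\succ\eta_1\ge R^{0.8}$. Put $\varepsilon_j=\eta_j/\phi$. Let $I$ be the set of $j$ for which $\varepsilon_j$ exceeds every infinitesimal of $K$. Choose an infinite $\ell\in K$ with $0<\ell\le\log R$ and $\varepsilon_j\le\ell^{-3}$ for $j\notin I$. We claim that there is a vector $v$ with
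$$|v|\le\ell(1+|\hat Y|)^2,\qquad \partial_v\varepsilon_j\ge1\ \ (j\in I),\qquad |\partial_v\varepsilon_j|\le1/\ell\ \ (j\notin I).\tag{4.2}$$

Suppose not, so that $I\ne\emptyset$. Let $B$ be the $K$-definable set where $0<\varepsilon_j\le\ell^{-3}$ for $j\notin I$ and no such vector exists. It contains our point. For each real $w>0$, the supremum of $\min_I\varepsilon_j$ on $B\cap\{\max_I\varepsilon_j\le w\}$ lies in $K$ and is therefore not infinitesimal. So the standard part of $(\varepsilon_j)_{j\in I}(B(K))$ meets the open orthant arbitrarily near $0$.

Curve selection gives a real curve in this standard part along which all coordinates have positive derivative. By definable choice, lift it up to infinitesimals to a $K$-definable curve $\hat Y(w)$ in $B$. At all but finitely many real $w$, the derivative of a $K$-definable function is bounded by difference quotients between nearby real points. Apply this to the lifting errors, to the $\varepsilon_j$ with $j\notin I$, and to the $\arctan\hat Y_i$. It shows that a real multiple of $\hat Y'(w)$ satisfies (4.2), a contradiction.

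Thus vectors (4.2) exist throughout a neighborhood. If $|\phi-m\cdot\eta|\le R^{0.1}$ at one of its points, then $m\cdot\varepsilon\sim1$ there. So $m_j\ne0$ for some $j\in I$, and $\partial_v(m\cdot\varepsilon)\ge1/2$. In the identity
$$\nabla(\phi-m\cdot\eta)=(\phi-m\cdot\eta)\,\nabla\phi/\phi-\phi\,\nabla(m\cdot\varepsilon),$$
the first term has norm at most $R^{0.4}$ and the second at least $R^{0.79}$. This proves (B2). ∎

### 4.3. The Decomposition Theorem

Call a nonempty lower set $\Omega\subset\mathcal H$ a *gap* if it has the following two properties.

- For every positive infinite $N\in\mathcal H$, some $h\in\Omega$ has $h+N\notin\Omega$.
- For every $h\in\mathcal H$, there is a positive infinite $D\in\mathcal H$ such that $h+D\in\Omega$ or $h-D\notin\Omega$.

**Theorem 4.4.**

1. *If $F$ is a proper integral over a base $(K,\nu)$, then for large $C$ the function $e^{-C\nu}F$ is a finite sum of pieces plus $O(1)$.*
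2. *Let $F$ be a proper integral over $\mathcal H$, and let $\Omega$ be a gap. Then $F$ is a finite sum $\sum e^{-\omega_i}P_i$, with $\omega_i\in\mathcal X$ and positive infinite $N_i\in\mathcal H$ such that $\omega_i-N_i\notin\Omega$ and $\omega_i-3N_i\in\Omega$. Each $P_i$ is bounded, or is a piece with $\phi\ge e^{N_i}$.*

*Proof.* Statement (1) follows from Proposition 2.2 and Lemmas 4.2 and 4.3, by induction on the dimension.

For (2), take a chart for the integrand at a point, and apply Lemma 4.3 to $e^\omega$ times the integrand, with $\omega\in\mathcal X$. Each leading exponent that arises has constant part $\omega-X$ with $X\in\mathcal X$. For all $\omega$ close enough to the gap, $|\omega-X|$ is asymptotic to a fixed infinite germ $D$. Changes in $\omega$ smaller than $\sqrt D$ do not affect the treatment of that term.

The procedure has finitely many steps. It is therefore the same for all $\omega$ close enough to the gap and all sufficiently small $\nu$. Its blocks have $R\ge D_0$ for one infinite germ $D_0$.

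Choose an infinite $N\le\log\log\log D_0$ that is sufficiently small. Choose $\omega$ so that $\omega-2N$ is within $o(N)$ of the gap, and let $\nu\prec N$ be an iterated logarithm. By Lemma 4.2, the pieces have $\phi\ge c\log D_0\ge e^N$. Put $\omega_i=\omega-C\nu$ and $N_i=N$. Finally, apply compactness, and apply induction to $e^{-\omega}$ times the integrals of lower dimension. ∎

## 5. Asymptotics of Integrals

This section proves principle (II), constructs the families of weights, and deduces the main theorem.

### 5.1. A Phragmén–Lindelöf Lemma

We use Beurling's estimate [GM, Theorem IV.6.1]. In a channel $\{x_0<x<x_3,\ 0<y<w(x)\}$, consider a point with abscissa at most $x_2$. The harmonic measure of the right side, seen from that point, is at most
$$\frac8\pi\exp\Big(-\pi\int_{x_2}^{x_3}\frac{dx}{w(x)}\Big).$$

**Lemma 5.1.** *Let $\tilde P$ be a finite sum of extensions from Proposition 3.6 along one curve, with $x$ deep enough for Lemma 3.7. Let $h_0\in\mathcal H$ with $h_0\ge x$. If $\log|\tilde P|\le h_0$ eventually on the real axis, then $\log|\tilde P(x+iy)|\le h_0(x)^2$ on $\Sigma$ for large $x$.*

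*Proof.* Put $u=\log|\tilde P|$, and consider $y\ge0$. Define
$$w(x,\lambda)=\max\ \frac{1.6}{\rho}\min(1,4\phi/\lambda),$$
where the maximum is over all points of the cells above $x$. This function is definable, continuous, less than $1$, and nonincreasing in $\lambda$. By Proposition 3.6(2), for large $\lambda$ the inequality $u(x+iy)\ge\lambda$ implies $y\le w(x,\lambda)$.

For every Pfaffian germ $h\ge x$, eventually
$$w(x,h)\le2h/h'.\tag{5.1}$$
To see this, choose a germ of maximizing points and use Lemma 3.7. If $4\phi\ge h$, l'Hôpital's rule gives $\phi'/\phi\ge(1-o(1))h'/h$. If $4\phi<h$, the same rule for the reciprocals gives $\phi'/(4\phi^2)\ge(1-o(1))h'/h^2$.

Fix a large real $T$. Choose a definable $C^1$ function $w_1(x,\lambda)$ between $w(x,e^{-T}\lambda/2)$ and $1.1$ times that value. Consider the equation
$$h'/h=2.5/w_1(x,h).$$
By (5.1), $h_0^2$ is eventually a strict subsolution, and no Pfaffian germ above it is a solution. So a solution starting on its graph at a large $x$ stays above it and blows up in finite time.

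Let $m(x)$ be the maximum of $u$ over abscissas at most $x$. Suppose that $m(x_1)\ge h_0(x_1)^2$ for some large $x_1$, and take the solution $h$ with $h(x_1)=h_0(x_1)^2$. Let $x_2$ be the last point where $m\ge h$. Define $x_3$ by $h(x_3)=e^Th(x_2)$, and put $\lambda=h(x_2)/2$.

Consider the channel of height $w(x,\lambda)$. On its right side $u\le e^Th(x_2)$, and on the rest of its boundary $u\le\lambda$. On $[x_2,x_3]$ we have $w(x,\lambda)\le w_1(x,h(x))$, so $\int_{x_2}^{x_3}dx/w\ge T/2.5$. Hence
$$m(x_2)\le h(x_2)\Big(\frac12+\frac8\pi e^{T-\pi T/2.5}\Big)<h(x_2),$$
a contradiction. The case $y\le0$ is symmetric. ∎

### 5.2. Curves That Cross a Cut

**Lemma 5.2.** *Let $(K,\nu)$ be a base with $K=\operatorname{dcl}(\mathcal H,Z)$, where either $\nu\in\mathcal H$ or $Z>\mathcal H$. Fix a base list and a neighborhood of $(x,Z)$. For sufficiently deep $x$, there are curves $Z_\theta$ on a common half-line $[x_0,\infty)$ with the following properties.*

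1. *They lie in the neighborhood and are admissible with uniform constants. Their initial points lie in a compact subset of the neighborhood.*
2. *The germ of each $Z_\theta$ is less than $Z$.*
3. *If $Z>\mathcal H$, then $\sup_\theta Z_\theta(x)=\infty$ for $x>x_0+1$. Otherwise $\sup_\theta Z_\theta$ is at least a germ greater than $Z$.*

*Proof.* Add to the list $\log|h|$ for infinite $h$, and $\log|h-\operatorname{st}h|$ for finite nonconstant $h$. Lemma 3.2 reduces control of the list to control of elements of $K_\nu$. Lemma 3.3 reduces this to a coordinate $Y$ for $Z$ and finitely many germs. Those germs are controlled and satisfy (3.4) once $x$ is deep, by Lemma 3.3 over $\mathbb R$ with coordinate $x$.

It therefore suffices to make $Y$ controlled and to satisfy (3.1), with absolute constants in (C1) and (3.1). Indeed, (C1) for the added logarithms then gives (3.4) on a small enough neighborhood.

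Below, $A$ and $B$ are germs in $\mathcal H_\nu$ close to the cut of $Y$, on opposite sides of it.

If $Y$ is small, let $A$ be on the side where $Z$ is smaller. Take
$$Y_\theta=\frac{xA+\theta B}{x+\theta}\quad(\theta>0),\qquad\delta=1/x.$$

Suppose that $Y$ is free and bounded by a germ. If an infinite germ lies below $Y$, choose $A\prec Y\prec B$ with $A\ge(\log B)^2$. This is possible because iterating $B\mapsto(\log B)^2$ eventually passes below the cut. Then deepen $x$. If no infinite germ lies below $Y$, take $B=x$ and $A=ae^{-1/x}$ with $a$ a large real. According as $Z$ increases or decreases with $Y$, take
$$Y_\theta=\Big(\frac1B+\frac1{\theta A}\Big)^{-1}\quad(\theta\ge2)\qquad\text{or}\qquad Y_\theta=A+\theta B\quad(0<\theta\le\tfrac12).$$
In both families $A\le Y\le B$, and $\dot Y/Y$ is a convex combination of $A'/A$ and $B'/B$. Put $\delta=\min(1/x,\dot Y/Y)$. Then $A'\le\dot Y\le B'$ and $\delta Y\le\dot Y\le\delta Y^2$. For infinite $A$, the last inequality uses $B'/B\le(\log B)^2/x$. Condition (C2) is inherited from $A$ and $B$.

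Finally, if $Z>\mathcal H$, take a large germ $A\ge x^3$. Put $\delta=1/x$, $s=x-x_0-1$ and
$$Y_\theta=Aq,\qquad q=\tfrac12\big(\theta s+\sqrt{\theta^2s^2+4\theta}\big)\quad(\theta\ge1).$$
Then $1/2\le q(x_0)\le1$ and $0<q'/q\le q$. Also $q/q'$ is the distance from $s$ to the branch points. These facts give (C1), (C2) and (3.1).

Statements (2) and (3) can be read off from the formulas. ∎

### 5.3. The Main Theorem

**Lemma 5.3.** *A proper integral is eventually $C^1$, and its derivative is a proper integral.*

*Proof.* It suffices to treat the volume of a definable family of bounded sets $S_x$. Take a Whitney stratification of $\overline S$ compatible with its boundary. For large $x$, the projection to $x$ is proper and is a submersion on each stratum. By Whitney's condition (a), the normal velocity of $\partial S_x$ is bounded, locally uniformly in $x$.

Let $\Phi(x)$ be the integral of this velocity over $\partial S_x$. Writing the boundary as a union of graphs of bounded slope shows that $\Phi$ is a proper integral. By the divergence theorem, the volume is a primitive of $\Phi$. So every proper integral is eventually continuous, and this applies to $\Phi$ as well. ∎

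**Theorem 5.4.** *Let $F$ be an integral (0.1). Either $F(x)=0$ for all large $x$, or $F\sim h$ for some nonzero $h\in\mathcal H$.*

*Proof.* Put
$$\Omega=\{h\in\mathcal H:F=O(e^{-h})\},\qquad V=\{h\in\mathcal H:\Omega+h=\Omega\}.$$
The set $\Omega$ is nonempty by Corollary 2.3, and $V$ is a convex group containing the bounded germs. The same corollary lets us replace $F$ by a proper integral over any base, up to any prescribed definable error.

*Step 1: a uniform estimate.* Suppose that $W_\theta\in\Omega$ for every $\theta$, and that
$$Fe^{W_\theta}=\tilde P_\theta+O(1)\quad\text{on }[x_0,\infty),$$
where $\tilde P_\theta$ is as in Lemma 5.1 and is bounded on $\partial\Sigma$. Suppose that both bounds are uniform in $\theta$.

Each $\tilde P_\theta$ is bounded on the real axis, so $\log|\tilde P_\theta|\le x^2$ eventually by Lemma 5.1. The classical Phragmén–Lindelöf theorem for a half-strip then bounds $\tilde P_\theta$ by its boundary values. Thus
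$$|F(x)|\le Ce^{-W_\theta(x)}\quad\text{for all $\theta$ and all $x\ge x_0$}.\tag{5.2}$$

*Step 2: if $V$ contains an infinite germ, then $F$ is eventually zero.* Let $W\in\mathbb U$ realize the cut $\Omega$. If $V=\mathcal H$, put $Z=W$ and $\nu=\sqrt W$.

Otherwise, the iterates of $\nu\mapsto e^{\Lambda(\nu)}$ eventually exceed any germ. So there is an infinite $\nu\in V\cap\mathcal X$ with $e^{\Lambda(\nu)}>V$. Choose $\omega\in\mathcal H$ with $|W-\omega|\le e^{\Lambda(\nu)}$, and put $Z=W-\omega$. Since $Z$ is at infinite distance from every germ, it is generic over $\mathcal H_\nu$.

In both cases $(\operatorname{dcl}(\mathcal H,Z),\nu)$ is a base. Apply Theorem 4.4(1) to $Fe^W$, and take the curves of Lemma 5.2. By Proposition 3.6, Step 1 applies with $W_\theta$ equal to $W-C\nu$ along these curves. If $V=\mathcal H$, then (5.2) gives $F(x)=0$ for $x>x_0+1$. Otherwise it gives $W^+-C\nu\in\Omega$ for a germ $W^+\notin\Omega$, which contradicts $\nu\in V$.

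*Step 3: $\Omega$ is not a gap.* Suppose that it is, and apply Theorem 4.4(2). Choose an iterated logarithm $N\prec\min N_i$, and choose $\omega\in\mathcal X$ within $o(N)$ of the gap. Add $N$ and the $\omega-\omega_i$ to the base lists, as Lemma 1.5(3) allows. Deepen $x$, take $\delta=1/x$, and put
$$W_\theta=\omega+N\,\frac{\theta-x}{\theta+x}\qquad(\theta>0).$$
Then $W_\theta\le\omega_i$ on the real axis. On the complex region used for the $i$-th piece, $|W_\theta-\omega_i|\le CN_i\le C\log\phi$. So the last assertion of Proposition 3.6 applies.

Each $W_\theta$ lies in $\Omega$, so (5.2) holds. Letting $\theta\to\infty$ gives $\omega+N\in\Omega$, a contradiction.

Call an integral $G$ *balanced* if $G=O(e^N)$ and $G\ne O(e^{-N})$ for every positive infinite $N\in\mathcal H$. Steps 2 and 3 show that every integral that is not eventually zero is a positive germ times a balanced integral. It remains to prove that a balanced integral has a finite nonzero limit.

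*Step 4: balanced integrals vary slowly.* Let $G$ be balanced and let $N\in\mathcal H$ be positive infinite. Choose an iterated logarithm $\nu\prec N$. By Theorem 4.4(1) over $(\mathcal H,\nu)$, for deep $x$ we have
$$Ge^{N-C\nu}=\tilde P+O(1).$$
Lemma 5.1 gives $\log|\tilde P|\le9N^2$ eventually on $\Sigma$. Cauchy's estimate on discs of radius $1/N'$ gives $|\tilde P'|\le N'e^{10N^2}$. Hence, for large $x$,
$$|N(x_1)-N(x)|\le e^{-N(x)^3}\ \Longrightarrow\ |G(x_1)-G(x)|\le e^{-N(x)/2}.\tag{5.3}$$

*Step 5: convergence.* We may assume that $G$ is proper. If $G'$ is eventually zero, we are done. Otherwise Lemma 5.3 and Steps 2 and 3 give $G'=hG_1$, with $h\in\mathcal H$ positive and $G_1$ balanced. The germ $h$ involves only finitely many iterated logarithms. So there is an iterated logarithm $\ell$ with $h\le\ell'/\ell^3$ or $h\ge\ell'$.

In the first case $G'=O(\ell'/\ell^2)$, so $G=a+O(1/\ell)$ for a real $a$. Since $G$ is balanced, $a\ne0$.

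In the second case put $N=(\log\ell)^{1/4}$. There are arbitrarily large $x$ with $|G_1(x)|\ge2e^{-N(x)/2}$. For such an $x$, define $x_1$ by $N(x_1)=N(x)+e^{-N(x)^3}$. By (5.3), $G_1$ has constant sign and absolute value at least $e^{-N(x)/2}$ on $[x,x_1]$. Therefore
$$|G(x_1)-G(x)|\ge e^{-N/2}\big(\ell(x_1)-\ell(x)\big)\ge e^{N^4-N^3-N}.$$
This contradicts $G=O(e^N)$. ∎

**Corollary 5.5.** *If $F$ is an integral defined on $\mathbb R$, then $\{F>0\}$ and $\{F=0\}$ are finite unions of points and intervals.*

*Proof.* Apply Theorem 5.4 to $F(\pm x)$ and to $F(a\pm1/x)$ for each real $a$. Then use the compactness of the extended real line. ∎

**Corollary 5.6.** *The germs of proper integrals form a differential domain. Its fraction field is a Hardy field containing $\mathcal H$, and each nonzero element of this field is asymptotic to an element of $\mathcal H$.*

*Proof.* They form a ring by Fubini's theorem. Now apply Lemma 5.3 and Theorem 5.4. ∎

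### 5.4. Examples and Remarks

**Example 5.7.** Theorem 5.4 applies to every polynomial, with coefficients in $\mathcal H$, in real Laplace transforms, real Mellin transforms and convolutions of definable functions. These may be evaluated at any definable arguments where they converge absolutely. Among them are $\Gamma(x)$ and $\Gamma(x)\zeta(x)$. If such a polynomial decays faster than every power of $x$ and is not eventually zero, then it is asymptotic to $\pm e^{-h}$ for a definable $h\succ\log x$. This is an exact form, for real kernels, of the passage from rapid to exponential decay in [CMS].

**Example 5.8.** The corresponding statement for the Fourier kernel fails, even for a function with a single complex singularity. The function $f(t)=(t+i)^{-2}e^{-i/(t+i)}$ is subanalytic on $\mathbb R$. For $\xi>0$, the residue at $-i$ gives
$$\int_{\mathbb R}f(t)e^{-2\pi i\xi t}\,dt=-4\pi^2\xi\,e^{-2\pi\xi}\sum_{m\ge0}\frac{(-2\pi\xi)^m}{m!\,(m+1)!}.$$
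The sum is $J_1(2\sqrt{2\pi\xi})/\sqrt{2\pi\xi}$, which changes sign infinitely often.

The proof of Theorem 5.4 gives no bound on the number of sign changes that is uniform in additional parameters. The remaining part of van den Dries's problem for this structure is as follows.

**Question 5.9.** Is the expansion of $\mathbb R_{\rm an,exp}$ by all parametric integrals of its definable functions o-minimal?
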